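\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PlCSP}{\operatorname{Pl\text{-}\#CSP}}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathscr T}
\newcommand{\C}{\mathscr C}
\newcommand{\K}{\mathbb K}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{{\bf On Matchgate Identities and a Dichotomy\\ for Higher Domain Planar \#CSP}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every finite domain and every finite set $\F$ of constraint functions with nonnegative algebraic values, we prove that planar \#CSP$(\F)$ is either \#P-hard or polynomial-time Turing equivalent to a decision problem in NP. The functions may have any arity and any pattern of zeros, and no symmetry is assumed. In the second case the partition function can be computed exactly from an oracle for planar satisfiability with four pinned variables. The result is a consequence of a structure theorem for planar gadgets. Unless the problem is \#P-hard, every system of Ising spins hidden in the domain obeys a Matchgate Identity, and this forces the support and the two-variable marginals of a gadget to determine what happens when two neighboring boundary variables are joined.
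\end{abstract}

\section{Introduction}

Counting perfect matchings is \#P-complete \cite{Val79}, but on planar graphs the algorithm of Fisher, Kasteleyn and Temperley (FKT) does it in polynomial time \cite{Kas67,TF61}. Valiant's holographic algorithms \cite{Val08} extend this to many problems in which no matchings are visible, by changing basis so that every local constraint becomes the signature of a matchgate. It has since been a central question how far the advantage of planarity reaches.

A natural setting for the question is the counting constraint satisfaction problem. Fix a domain of size $q$ and a finite set $\F$ of functions on it. An instance of \#CSP$(\F)$ applies functions from $\F$ to tuples of variables, and asks for the sum over all assignments of the product of the function values. For unrestricted instances there is a dichotomy on every finite domain, in the unweighted case \cite{Bul13,DR13}, for nonnegative weights \cite{CCL16}, and for complex weights \cite{CC17}. For the planar problem $\PlCSP(\F)$ the answer is known when $q=2$ \cite{CLX17,GW20,CF22}. The problems that planarity makes tractable are those in which the Hadamard transformation turns all constraints, and all {\sc Equality} functions, into matchgate signatures.

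Fu \cite{Fu17} used the Matchgate Identities to show that this method stops at $q=2$. If $q\ge3$, no holographic transformation of full rank takes an {\sc Equality} of arity at least three to a matchgate signature. This excludes one algorithm, but it does not tell us which problems are hard. For example, two independent Ising models form a problem with $q=4$ that is solved by two runs of FKT.

Progress on higher domains has concerned a single symmetric binary constraint, that is, planar graph homomorphisms. After work on small domains and on special matrices \cite{CM23,CMY26}, Liu and Meng \cite{LM26} and Cai and Tang \cite{CT26} classified all nonnegative symmetric matrices. For constraints of higher arity we know of no previous classification, even for unweighted constraints with $q=3$. Whistler \cite{Whi26} has shown that when signed or complex values are allowed, tractability of planar \#CSP is undecidable unless ${\rm FP}={\rm\#P}$.

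In this paper we treat all nonnegative constraints on all finite domains. Let $\operatorname{Pl\text{-}CSP}_4(\F)$ be the following decision problem. Given a planar instance over $\F$ and values for at most four variables on a common face, is there an extension to an assignment of positive weight?

\begin{theorem}\label{main}
Let $\F$ be any finite set of functions with nonnegative algebraic values on any finite domain. Then at least one of the following holds.
\begin{enumerate}
\item $\PlCSP(\F)$ is {\rm\#P}-hard.
\item $\PlCSP(\F)$ is polynomial-time Turing equivalent to a language in {\rm NP}, and it is computable in polynomial time with an oracle for $\operatorname{Pl\text{-}CSP}_4(\F)$.
\end{enumerate}
\end{theorem}

By Toda's theorem \cite{Tod91}, the two cases are exclusive unless the polynomial hierarchy collapses. A dichotomy between ${\rm FP}^{\rm NP}$ and \#P-hardness was previously obtained for Eulerian orientation problems by Meng, Wang and Xia \cite{MWX25}. The oracle in Theorem~\ref{main} sees only the supports of the functions. It can therefore be removed whenever the CSP dichotomy theorem \cite{Bul17,Zhu20} applies to them.

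\begin{coro}\label{taylor}
If the supports of the functions in $\F$ have a common idempotent weak near-unanimity polymorphism, then $\PlCSP(\F)$ is either in {\rm FP} or {\rm\#P}-hard.
\end{coro}

The two cases of Theorem~\ref{main} are separated by two conditions, stated in Section~\ref{sec:hard}. The first says that every binary gadget is built from rank-one matrices and Ising interactions. Its necessity follows from \cite{LM26,CT26}. The second says that the Ising spins found in this way satisfy the Matchgate Identity of arity four. To prove its necessity we show that a system of $m$ inseparable spins has a partition function that is the $m$-th power of a Boolean one, and then apply \cite{CF22}. So matchgates do govern higher domains, although by \cite{Fu17} no single holographic transformation displays them.

The main work, in Section~\ref{sec:structure}, is to show that these two conditions are sufficient. The usual tools for higher arity are not available in the plane. We cannot treat a tuple of variables as one variable, we cannot pin variables, and we cannot even glue a gadget to its mirror image. We instead place copies of a gadget in a ring and apply the Matchgate Identity to the ring. This shows that the higher-order information in a gadget that is not fixed by its support and its pair marginals has no effect on planar computations. Section~\ref{sec:algorithm} turns this into an algorithm.

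We leave open for which $\F$ the language in Theorem~\ref{main} is in P. We also do not claim that the two conditions are decidable. The algorithm for a given $\F$ uses finitely many constants whose existence we prove non-constructively.

\section{Preliminaries}

Let $\K$ be the field of real algebraic numbers, $\K_+$ the multiplicative group of its positive elements, and $D$ the domain. A \emph{signature} of arity $n$ is a map $D^n\to\K$. Signatures are nonnegative unless we say otherwise. Reductions are polynomial-time Turing reductions, and each works in a fixed number field.

An instance $\Omega$ of $\PlCSP(\F)$ is a plane bipartite multigraph on variables and constraints. Each constraint is labeled by some $f\in\F$, and its edges list the arguments of $f$ counterclockwise. The output $Z(\Omega)$ is the sum over all assignments of the product of the constraint values. This is the convention of \cite{CF22}. The version that asks only for a planar incidence graph is the special case in which $\F$ is closed under permuting arguments.

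A \emph{gadget} of arity $n$ is an instance drawn in a disc, with $n$ \emph{legs} that run from variables to the boundary and are numbered counterclockwise. Several legs may start at one variable. Its signature gives the total weight of the assignments with prescribed values on the legs. We can rotate a gadget, duplicate a leg, \emph{forget} a leg by summing over it, or multiply by a binary signature on two consecutive legs. We can also \emph{attach} a binary signature $L$ to a leg $u$, which replaces $f(\dots,u,\dots)$ by $\sum_u f(\dots,u,\dots)L(u,u')$. The \emph{marginal} on a set of legs is obtained by forgetting all the others.

We view binary signatures as matrices, with inner product $\langle G,G'\rangle=\sum G(x,y)G'(x,y)$. The product $GG'$, the transpose $G^T$, the entrywise product $G\circ G'$, and the diagonal matrix of row sums of $G$ are all realized by gadgets.

\begin{definition}
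A \emph{block} of a nonnegative matrix $G$ is a nonempty set $A\times B$ on which $G$ is positive, such that $G$ has no other nonzero entries in the rows $A$ or the columns $B$. We say $G$ has \emph{product form} if its support is a union of blocks and, on each block,
\begin{equation}\label{product}
G(x,y)=a(x)\,b(y)\exp\Big(\sum_{d=1}^kJ_d\,\alpha_d(x)\beta_d(y)\Big).
\end{equation}
Here $k\ge0$, $\alpha:A\to\{\pm1\}^k$, $\beta:B\to\{\pm1\}^k$, and $a,b$ are positive and \emph{balanced}: $a$ takes the same multiset of values on all $2^k$ fibers of $\alpha$, and $b$ does so on the fibers of $\beta$.
\end{definition}

By balance, the row sums of \eqref{product} are proportional to $a$ and its column sums to $b$. We may always arrange that every $J_d>0$, by dropping the coordinates with $J_d=0$ and changing signs of the $\beta_d$.

We use two known dichotomy theorems.

\begin{theorem}[{\cite[Theorem 1.1]{LM26}; see also \cite{CT26}}]\label{LM}
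Let $M$ be a symmetric matrix with nonnegative algebraic entries. Counting weighted homomorphisms from planar graphs to $M$ is {\rm\#P}-hard unless each connected component of $M$ is, after relabeling,
\[
[0],\qquad aa^T\otimes W,\qquad\text{or}\qquad\begin{pmatrix}0&ab^T\\ ba^T&0\end{pmatrix}\otimes W,
\]
where $a,b$ are positive vectors and $W$ is a possibly empty tensor product of matrices $\left(\begin{smallmatrix}1&\rho\\ \rho&1\end{smallmatrix}\right)$ with $\rho>0$.
\end{theorem}

\begin{coro}\label{LMcor}
If a nonnegative algebraic matrix $G$ does not have product form, then $\PlCSP(\{G\})$ is {\rm\#P}-hard.
\end{coro}
\begin{proof}
Apply Theorem~\ref{LM} to $M=\left(\begin{smallmatrix}0&G\\ G^T&0\end{smallmatrix}\right)$. A connected input graph has value $0$ unless it is bipartite. In that case its value is the sum of two values of $\PlCSP(\{G\})$, one for each way of directing all edges from one side to the other.
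\end{proof}

\begin{theorem}[\cite{CF22}]\label{CF}
For a finite set $\mathcal G$ of Boolean signatures with complex algebraic values, $\PlCSP(\mathcal G)$ is {\rm\#P}-hard unless all members of $\mathcal G$ are affine, or all are of product type, or all have Hadamard transforms that are matchgate signatures.
\end{theorem}

The nonzero values of an affine signature have equal modulus, and a binary signature of product type with full support has rank one. So the Ising signature $1+\frac12zz'$, where $z,z'\in\{\pm1\}$, belongs to neither of the first two classes. Every matchgate signature $\Gamma$ of arity four satisfies the Matchgate Identity \cite{CG14}
\begin{equation}\label{MGI}
\Gamma^{0000}\Gamma^{1111}-\Gamma^{1100}\Gamma^{0011}+\Gamma^{1010}\Gamma^{0101}-\Gamma^{1001}\Gamma^{0110}=0 .
\end{equation}

We now fix $\F$ and collect the matrices that it can simulate.

\begin{definition}
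A nonnegative algebraic matrix $G'$ is a \emph{specialization} of $G$ if it vanishes wherever $G$ does, and every relation $\prod_{i=1}^rG(e_i)=\prod_{i=1}^rG(e_i')$ among nonzero entries of $G$ also holds for $G'$. Let $\T$ be the smallest set of matrices that is closed under specialization and contains the signature of every binary gadget over $\F\cup\T$.
\end{definition}

Positive scalar multiples are specializations. So is the result of applying an endomorphism of $\K_+$ to all nonzero entries. In particular, $\T$ is closed under rational entrywise powers, and if $G\in\T$ has support $S$, then $\T$ contains the $0$-$1$ matrix $\one_S$ with that support.

Part (a) of the next lemma is standard interpolation, and part (b) is a two-terminal version of \cite[Lemma 2.3]{LM26}.

\begin{lemma}\label{simulate}
Let $\T_0\subseteq\T$ be finite.
\begin{enumerate}
\item[(a)] $\PlCSP(\F\cup\T_0)$ reduces to $\PlCSP(\F)$.
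\item[(b)] Computing the whole matrix of a given binary gadget over $\F\cup\T_0$ reduces to $\PlCSP(\F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Each member of $\T$ is obtained in finitely many steps, and gadgets are simulated by substitution. So it suffices to simulate a specialization $G'$ of $G$ by $G$. Given an instance with $r$ occurrences of $G'$, replace each by $j$ parallel copies of $G$. The value becomes $\sum_\lambda c_\lambda\lambda^j$, where $\lambda$ runs over the polynomially many distinct products of $r$ nonzero entries of $G$. A Vandermonde system gives the $c_\lambda$. The required value is $\sum_\lambda c_\lambda\lambda'$, where $\lambda'$ is the corresponding product of entries of $G'$.

(b) Fix binary gadgets $H_1,\dots,H_p$ whose matrices form a basis of the span of all binary gadgets over $\F\cup\T_0$. For a given gadget $G$, each $\langle G,H_i\rangle$ is the value of a planar instance. These numbers determine $G$, since the Gram matrix of the basis is nonsingular.
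\end{proof}

Let $\T_S$ be the set of members of $\T$ with support $S$. Let $\T(A,B)$ be the set of restrictions to $A\times B$ of the members of $\T$ that have $A\times B$ as a block. Logarithms and exponentials of matrices are always entrywise and are taken on the support. The idea of working with the vector space of such logarithms is from \cite{CT26}.

\begin{lemma}\label{torus}
Let $\Sigma$ be a nonempty set of the form $\T_S$ or $\T(A,B)$. There is a real vector space $U$, spanned by rational matrices and containing the constants, such that $\Sigma$ consists of the positive algebraic matrices $G$ (on $S$ or $A\times B$) with $\log G\in U$. Moreover $\Sigma$ has a \emph{generic} member $G^*$, from which every member is obtained by an endomorphism of $\K_+$.
\end{lemma}
\begin{proof}
The set $\Sigma$ is closed under entrywise products, positive scalars and endomorphisms of $\K_+$, and $\K_+$ is a vector space over $\mathbb Q$. The rational matrices $\Psi$ such that $\gamma^\Psi\in\Sigma$ for all $\gamma\in\K_+$ form a rational vector space. Let $U$ be its real span.

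Write a positive algebraic matrix as $G=\prod_i\gamma_i^{\Psi_i}$, with rational $\Psi_i$ and multiplicatively independent $\gamma_i$. Applying endomorphisms that send all but one $\gamma_i$ to $1$, we see that $G\in\Sigma$ if and only if all $\Psi_i\in U$. This is equivalent to $\log G\in U$, because $U$ is defined by rational equations and the $\log\gamma_i$ are linearly independent over $\mathbb Q$. For $G^*$, take the $\Psi_i$ to be a basis of $U$ and the $\gamma_i$ to be distinct primes.
\end{proof}

We write $U_S$ for the space belonging to $\T_S$. Differentiating $\exp(t\Psi)$ at $t=0$ shows that $U_S$ lies in the real linear span of $\T_S$.

Let $\mathscr V_n\subseteq\K^{D^n}$ be the Zariski closure of the set of signatures of $n$-ary gadgets over $\F\cup\T$. Let $\C_n$ be the set of its nonnegative points, and $\C=\bigcup_n\C_n$.

\begin{lemma}\label{closure}
Every gadget built from members of $\C$ has its signature in $\C$, and $\C_2=\T$.
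\end{lemma}
\begin{proof}
The signature of a gadget is a polynomial function of the signatures in it, and this gives the first claim. For each $S$ with $\T_S\neq\emptyset$, consider the variety of matrices that vanish outside $S$ and satisfy all relations $\prod_{i=1}^rG(e_i)=\prod_{i=1}^rG(e_i')$, with $e_i,e_i'\in S$, that hold for the generic member $G^*$ of $\T_S$. This variety contains $\T_S$. Its nonnegative points are specializations of $G^*$, so they lie in $\T$. The union of these finitely many varieties contains $\mathscr V_2$. Hence $\C_2\subseteq\T$, and the reverse inclusion is clear.
\end{proof}

\section{The Matchgate Identity is necessary on every domain}\label{sec:hard}

Our first condition on $\F$ is the following.
\begin{quote}
{\bf Condition I.} Every matrix in $\T$ has product form.
\end{quote}
If it fails, then $\PlCSP(\F)$ is \#P-hard by Corollary~\ref{LMcor} and Lemma~\ref{simulate}. We assume Condition I from now on. All matrices with a given block can then be written in the same coordinates.

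\begin{lemma}\label{normal}
Suppose $\T(A,B)\ne\emptyset$. There are maps $\alpha:A\to\{\pm1\}^k$ and $\beta:B\to\{\pm1\}^k$, and a partition of $\{1,\dots,k\}$ into \emph{classes}, with the following properties. For a class $C$ put $E_C(x,y)=\sum_{d\in C}\alpha_d(x)\beta_d(y)$.
\begin{enumerate}
\item[(a)] Every member of $\T(A,B)$ equals $a(x)b(y)\exp(\sum_CJ_CE_C)$, with $a,b$ balanced and $J_C$ real.
\item[(b)] For each class $C$ and each algebraic $t\in(-1,1)$, the matrix $\Lambda_t=\prod_{d\in C}(1+t\alpha_d(x)\beta_d(y))$ is in $\T(A,B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write the generic member $G^*$ in the form \eqref{product}, with all $J_d>0$ and with $a,b,e^{J_d}$ algebraic. Put $d$ and $d'$ in the same class when $J_d=J_{d'}$. Applying endomorphisms gives (a).

For (b), we may remove the factors $a$ and $b$ by dividing by the row and column sums. Taking the entrywise $s$-th power, for rational $s$, gives a member $G_s$ proportional to $\prod_d(1+\tanh(sJ_d)\alpha_d\beta_d)$. The member $G_s(G_s^TG_s)^j$ is proportional to $\prod_d(1+\tanh^{2j+1}(sJ_d)\alpha_d\beta_d)$. So the space $U$ of Lemma~\ref{torus} contains
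\[
\sum_d\operatorname{artanh}\big(\tanh^{2j+1}(sJ_d)\big)\,\alpha_d\beta_d .
\]
Divide by $s^{2j+1}$ and let $s\to0$. We get $\sum_dJ_d^{2j+1}\alpha_d\beta_d\in U$ for all $j\ge0$, and a Vandermonde system gives $E_C\in U$. Finally, $\log\Lambda_t$ is a constant plus a multiple of $E_C$.
\end{proof}

\begin{definition}
A \emph{chart} is a pair $(A,\eps)$, where $\eps=(\alpha_d)_{d\in C}:A\to\{\pm1\}^m$ comes from a class $C$ of size $m$ as in Lemma~\ref{normal}. For $x,y\in A$ we put
\[
E(x,y)=\sum_{d}\eps_d(x)\eps_d(y),\qquad K_t(x,y)=\prod_d\big(1+t\,\eps_d(x)\eps_d(y)\big).
\]
\end{definition}

\begin{lemma}\label{chart}
The members of $\T(A,A)$ that depend only on $\eps(x)$ and $\eps(y)$ are exactly the positive algebraic multiples of the matrices $K_t$, with $t\in(-1,1)$ algebraic.
\end{lemma}
\begin{proof}
We have $\Lambda_t\Lambda_{t'}^T=|B|K_{tt'}$, so all these matrices occur. Conversely, let $N\in\T(A,A)$ depend only on $\eps$. Then $N\Lambda_{1/2}\in\T(A,B)$ depends only on the coordinates in $C$. Write it as in Lemma~\ref{normal}(a). The function $a$ is proportional to the row sums, so it is constant on each fiber of $\alpha$. Being balanced, it is constant. The same holds for $b$, and then $J_{C'}=0$ for $C'\ne C$. Thus $N\Lambda_{1/2}$ is proportional to some $\Lambda_\tau$.

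Right multiplication by $\Lambda_{1/2}$ is injective on matrices that depend only on $\eps$, and it takes $K_{2\tau}$ to $|A|\Lambda_\tau$. So $N$ is a positive multiple of $K_{2\tau}$, and positivity of $N$ gives $|2\tau|<1$.
\end{proof}

When $K_t$ or $\Lambda_t$ is used as a constraint, we mean a member of $\T$ that has it as a block. The other blocks will never matter.

Given a chart and a signature $f$ of arity four, write $\langle h\rangle=\sum_{x\in A^4}f(x)h(x)$ and $E_{ij}=E(x_i,x_j)$. Our second condition is a form of the Pfaffian formula for boundary correlations in the planar Ising model \cite{GBK78}.
\begin{quote}
{\bf Condition II.} For every chart, the signature of every gadget of arity four over $\F\cup\T$ satisfies
\begin{equation}\label{wick}
\langle1\rangle\langle E_{12}E_{34}\rangle-\langle E_{12}\rangle\langle E_{34}\rangle=\frac1m\Big(\langle E_{14}\rangle\langle E_{23}\rangle-\langle E_{13}\rangle\langle E_{24}\rangle\Big).
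\end{equation}
\end{quote}

If $m>1$, Lemma~\ref{chart} shows that no binary gadget isolates one of the $m$ spins. We obtain a Boolean problem by taking an $m$-th root instead.

Let $g$ be the signature of a gadget over $\F\cup\T$. Call $g$ \emph{adapted} to the chart if it vanishes unless all or none of its arguments are in $A$, and if on arguments in $A$ it is positive and depends only on their images under $\eps$. For a plane instance $\Omega$ whose constraints are $g$ and matrices $K_t$, let $Z_A(\Omega)$ be its partition function when the variables range over $\{\pm1\}^m$. This is the sum over assignments into $A$, divided by $|A|/2^m$ for each variable.

\begin{lemma}\label{root}
For every adapted $g$ there is a real algebraic Boolean signature $\varphi$, possibly with negative values, such that for all such $\Omega$,
\[
Z_A(\Omega)^{1/m}=Z(\Omega^\varphi).
\]
Here $\Omega^\varphi$ is the instance on the domain $\{\pm1\}$ obtained by replacing $g$ with $\varphi$ and $K_t$ with $1+tzz'$.
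\end{lemma}
\begin{proof}
Put $\zeta(\Omega)=Z_A(\Omega)^{1/m}>0$. We first derive some linear relations for $\zeta$.

Let $x,y$ be distinct variables on a common face. If $\Omega$ is connected, the binary gadget with legs at $x$ and $y$ has $A\times A$ as a block, and depends only on $\eps$ there. By Lemma~\ref{chart}, the joint distribution of $x$ and $y$ is proportional to some $K_\tau$. Taking $y$ to be a new variable joined to $x$ by $K_0$, we see that every variable is uniformly distributed. So the statement about $x$ and $y$ also holds for disconnected $\Omega$, with $\tau=0$ if they lie in different components.

Adding a constraint $K_t(x,y)$ therefore multiplies $\zeta$ by $1+t\tau$. Identifying $x$ with $y$, which gives an instance denoted $\Omega/xy$, multiplies $\zeta$ by $(1+\tau)/2$. Hence
\begin{equation}\label{delcon}
\zeta\big(\Omega+K_t(x,y)\big)=(1-t)\,\zeta(\Omega)+2t\,\zeta(\Omega/xy),
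\end{equation}
and this is also true if $x=y$. An isolated variable contributes a factor $2$. By uniformity, if $\Omega$ is the union of $\Omega_1$ and $\Omega_2$ with exactly one variable in common, then $\zeta(\Omega)=\frac12\zeta(\Omega_1)\zeta(\Omega_2)$.

Next let $x,y,z$ lie on a common face. Put a new variable $w$ in the face and join it to each of them by $K_t$. The substitution $w\mapsto-w$ shows that the resulting value of $\zeta$ is an even function of $t$. By \eqref{delcon} it is a polynomial in $t$, in which the coefficient of $t^3$ is
\[
8\zeta(\Omega/xyz)-4\big(\zeta(\Omega/xy)+\zeta(\Omega/yz)+\zeta(\Omega/xz)\big)+6\zeta(\Omega)-2\zeta(\Omega).
\]
This coefficient must vanish, so
\begin{equation}\label{three}
\zeta(\Omega/yz)=\zeta(\Omega)+2\zeta(\Omega/xyz)-\zeta(\Omega/xy)-\zeta(\Omega/xz).
\end{equation}
(This is the Jones--Wenzl relation at loop value $\sqrt2$ \cite{Wen87}.)

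Write $\Gamma|\Gamma'$ for the instance obtained by placing $n$-ary gadgets $\Gamma$ and $\Gamma'$ inside and outside a circle and connecting their legs. We claim that there are rational numbers $c_j$ and gadgets $\Pi_j,\Pi_j'$ without constraints, depending only on $n$, such that
\begin{equation}\label{cut}
\zeta(\Gamma|\Gamma')=\sum_jc_j\,\zeta(\Gamma|\Pi_j)\,\zeta(\Pi_j'|\Gamma')
\end{equation}
for all $\Gamma,\Gamma'$ built from $g$ and the $K_t$. The case $n=1$ was noted above. For $n\ge2$, leave the second pair of legs unconnected, and call their variables $y$ and $z$. Let $x$ be the variable at the first pair. Then $x,y,z$ lie on a common face, and \eqref{three} expresses $\zeta(\Gamma|\Gamma')$ by four terms. In each term, each of $\Gamma$ and $\Gamma'$ has had its second leg either forgotten or merged with its first, and the two are connected by $n-1$ legs. The claim follows by induction.

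Let $\Gamma_g$ be the gadget consisting of one constraint $g$. Define $\varphi=\sum_jc_j\,\zeta(\Gamma_g|\Pi_j)\,[\Pi_j']$, where $[\Pi_j']$ is the signature of $\Pi_j'$ on the Boolean domain. Equations \eqref{cut} and \eqref{delcon} remove an occurrence of $g$ or of $K_t$ from $\zeta(\Omega)$. By linearity, $Z(\Omega^\varphi)$ obeys the same two recurrences. On an instance with $r$ variables and no constraints, both quantities are $2^r$. So they are always equal.
\end{proof}

\begin{theorem}\label{hard}
If Condition I or Condition II fails, then $\PlCSP(\F)$ is {\rm\#P}-hard.
\end{theorem}
\begin{proof}
We may assume that Condition I holds and that a gadget signature $f$ violates \eqref{wick}. In particular $f$ is not identically zero on $A^4$. Attach $K_{1/2}$ to every leg, and multiply by $K_0$ on the pairs of legs $(1,2)$, $(2,3)$ and $(3,4)$. The resulting signature $g$ is adapted. Up to the common factor $|A|^4$, this operation fixes $\langle1\rangle$, divides each $\langle E_{ij}\rangle$ by $4$, and divides $\langle E_{12}E_{34}\rangle$ by $16$. So $g$ also violates \eqref{wick}.

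Take $\varphi$ from Lemma~\ref{root}. The sum of its values is positive. Let $\tau_{ij}$ and $\omega$ be the sums $\sum_z\varphi(z)z_iz_j$ and $\sum_z\varphi(z)z_1z_2z_3z_4$, divided by $\sum_z\varphi(z)$. Apply the lemma to one copy of $g$ with one or two constraints $K_t$ added. For the moments of $g$ this gives
\[
\frac{\langle K_t(x_i,x_j)\rangle}{\langle1\rangle}=(1+t\tau_{ij})^m,\qquad
\frac{\langle K_t(x_1,x_2)K_{t'}(x_3,x_4)\rangle}{\langle1\rangle}=(1+t\tau_{12}+t'\tau_{34}+tt'\omega)^m .
\]
Comparing coefficients, $\langle E_{ij}\rangle/\langle1\rangle=m\tau_{ij}$ and $\langle E_{12}E_{34}\rangle/\langle1\rangle=m\omega+m(m-1)\tau_{12}\tau_{34}$. Thus \eqref{wick} for $g$ is equivalent to
\[
\omega-\tau_{12}\tau_{34}+\tau_{13}\tau_{24}-\tau_{14}\tau_{23}=0,
\]
which is \eqref{MGI} for the Hadamard transform of $\varphi$. That transform is therefore not a matchgate signature. By Theorem~\ref{CF}, $\PlCSP(\{\varphi,1+\frac12zz'\})$ is \#P-hard.

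Let $\Omega^\varphi$ be a connected instance of this problem. Put two legs on one variable of $\Omega$, and compute the resulting matrix by Lemma~\ref{simulate}(b). The sum of its diagonal entries in $A$ gives $Z_A(\Omega)$. The positive $m$-th root of $Z_A(\Omega)$ is $Z(\Omega^\varphi)$. It lies in a fixed number field, so it can be found in polynomial time by factoring \cite{Len83}.
\end{proof}

\section{The structure of planar gadgets}\label{sec:structure}

For the rest of the paper we assume Conditions I and II. Since \eqref{wick} is a polynomial identity, it holds for every member of $\C_4$.

We will often replace a class by its chart, as follows. Let $C$ be a class for $A\times B$, with chart $(A,\eps)$, and let $f$ have legs $x$ and $y$. To \emph{convert} $y$ is to attach $\Lambda_{1/2}^T$ to it, giving a signature $\tilde f$ with a new leg $\tilde y$. For fixed values of the other legs,
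\begin{equation}\label{convert}
\sum_{x,\tilde y\in A}\tilde f=|A|\sum_{x\in A,\,y\in B}f,\qquad
\sum_{x,\tilde y\in A}\tilde f\,E(x,\tilde y)=\frac{|A|}2\sum_{x\in A,\,y\in B}f\,E_C(x,y).
\end{equation}

The first consequence of Condition II is that the correlation between two legs does not depend on the value of a third.

\begin{lemma}\label{third}
Let $h\in\C_3$ have legs $x,y,u$, in either cyclic order, and let $(A,\eps)$ be a chart. There is a constant $e$ such that, for every $u$,
\[
\sum_{x,y\in A}h\,E(x,y)=e\sum_{x,y\in A}h .
\]
The same holds with a class $E_C$ of $A\times B$ in place of $E$, and sums over $x\in A$, $y\in B$.
\end{lemma}
\begin{proof}
By \eqref{convert} it suffices to prove the first statement. It is symmetric in $x$ and $y$, so assume the order is $x,y,u$. Let $P(u)$, $V(u)$, $X(u)$, $Y(u)$ be the sums over $x,y\in A$ of $h$, $hE$, $h\eps(x)$, $h\eps(y)$. Join two copies of $h$ at $u$. The result has legs $x,y,x',y'$ in this order, and \eqref{wick} reads
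\[
\|P\|^2\|V\|^2-\langle P,V\rangle^2=\frac1m\big(\langle X,Y\rangle^2-\|X\|^2\|Y\|^2\big).
\]
By the Cauchy--Schwarz inequality the left side is at least $0$ and the right side is at most $0$. So $P$ and $V$ are linearly dependent. Since $V$ vanishes wherever $P$ does, $V=eP$.
\end{proof}

The next lemma is the uniqueness part of Birch's theorem on log-linear models \cite{Bir63}.

\begin{lemma}\label{birch}
Let $G,G'\in\T_S$. If $\langle G-G',\Theta\rangle=0$ for all $\Theta\in U_S$, then $G=G'$. In particular, $G=G'$ if they have the same row sums, the same column sums, and the same inner product with $E_C$ for every class $C$ of every block.
\end{lemma}
\begin{proof}
Take $\Theta=\log G-\log G'$. Every term of $\langle G-G',\Theta\rangle$ is nonnegative, and it is zero only where $G=G'$. By Lemma~\ref{normal}(a), on each block every $\Theta\in U_S$ is the sum of a function of $x$, a function of $y$, and a linear combination of the $E_C$.
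\end{proof}

An \emph{environment} $\Xi$ is a gadget over $\F\cup\T$ with one additional unlabeled constraint. We write $\Xi[f]$ for its signature when that constraint is labeled $f$. By nonnegativity, the support of $\Xi[f]$ depends only on the support of $f$.

\begin{definition}\label{sim}
For $f,f'\in\C_n$ we write $f\sim f'$ if
\begin{enumerate}
\item[(i)] $f$ and $f'$ have the same marginal on every set of at most two legs, and
\item[(ii)] $\Xi[f]$ and $\Xi[f']$ have the same support for every binary environment $\Xi$.
\end{enumerate}
\end{definition}

Property (ii) holds if $f$ and $f'$ have the same support, and it is preserved when both are placed in any environment. The relation $\sim$ is preserved by rotating, forgetting and duplicating legs.

For $f\in\C_4$ with legs $x,y,u,v$, and any matrix $H$, put
\[
\Phi_f(H)(x,y)=\sum_{u,v}f(x,y,u,v)H(u,v).
\]
If $H\in\T$ then $\Phi_f(H)\in\T$. Our goal is the following theorem.

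\begin{theorem}\label{determine}
If $f\sim f'$ have arity four, then $\Phi_f(H)=\Phi_{f'}(H)$ for every $H\in\T$.
\end{theorem}

We begin with operations on a single leg.

\begin{lemma}\label{attach}
The relation $\sim$ is preserved by attaching the same $L\in\T$ to the same leg.
\end{lemma}
\begin{proof}
Let $u$ be the leg. Pair marginals that involve $u$ are just multiplied by $L$. Consider two other legs $x,y$, and let $h,h'$ be the marginals of the two signatures on $x,y,u$. The new marginals on $x,y$ are $G=\sum_uh\,w(u)$ and $G'=\sum_uh'\,w(u)$, where $w$ is the vector of row sums of $L$.

They have the same support by (ii). Their row and column sums are determined by the marginals on $x,u$ and on $y,u$, so these agree. For a class $C$ of a block $A\times B$, Lemma~\ref{third} gives $\sum_{A\times B}GE_C=e\sum_{A\times B}G$, and likewise for $G'$. The constant $e$ is the mean of $E_C$ on $A\times B$ under the original marginal on $x,y$, so it is the same in both cases. By Lemma~\ref{birch}, $G=G'$.
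\end{proof}

\begin{lemma}\label{sums}
If $f\sim f'$ have arity four and $H\in\T$, then $\Phi_f(H)$ and $\Phi_{f'}(H)$ have the same support, row sums and column sums. The row and column sums also agree for every $H$ in the real span of $\T$.
\end{lemma}
\begin{proof}
The supports agree by (ii). Let $r,r'\in\C_1$ be the two vectors of row sums. For $w\in\C_1$, attach the diagonal matrix of $w$ to the leg $x$. By Lemma~\ref{attach} the resulting marginals on $u,v$ agree. Taking their inner products with $H$ gives $\langle r,w\rangle=\langle r',w\rangle$. The choices $w=r$ and $w=r'$ give $r=r'$. Columns are treated in the same way, and the last statement follows by linearity.
\end{proof}

The next lemma is the heart of the proof. In it and afterwards, a sum involving $f$ runs over all four legs, subject to the conditions shown, unless the summation variables are stated.

\begin{lemma}\label{ring}
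Let $f\sim f'$ have legs $x,y,u,v$, let $(A,\eps)$ be a chart, and let $\T_S\ne\emptyset$. Suppose that on the support of $f$ we have $(u,v)\in S$, and $x\in A$ if and only if $y\in A$. Suppose also that for every block $A'\times B'$ of $S$,
\begin{equation}\label{unbiased}
\sum_{x\in A,\ u\in A'}f\,\eps(x)=\sum_{x\in A,\ u\in A'}f\,\eps(y)=0 .
\end{equation}
Then for all $\Psi\in U_S$,
\[
\sum_{x\in A}(f-f')\,E(x,y)\,\Psi(u,v)=0 .
\]
\end{lemma}
\begin{proof}
The hypotheses involve only pair marginals, so they hold for $f'$ too. We may assume that $\Psi$ is rational and that $f$ has positive weight on $x\in A$. Let $e$ be the mean of $E(x,y)$ conditioned on $x\in A$, which is the same for $f$ and $f'$.

For $g\in\{f,f'\}$ define matrices with rows indexed by $v$ and columns by $u$, by summing over $x,y\in A$:
\[
P_g=\sum_{x,y}g,\qquad V_g=\sum_{x,y}g\,(E-e),\qquad X_g^d=\sum_{x,y}g\,\eps_d(x),\qquad Y^d_g=\sum_{x,y}g\,\eps_d(y).
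\]
They are all supported on the transpose of $S$. The row and column sums of $P_g$, $X_g^d$, $Y_g^d$ are determined by pair marginals, so they do not depend on $g$. The row and column sums of $V_g$ are zero by Lemma~\ref{third}. The matrices $X_g^d$ and $Y_g^d$ sum to zero on each block by \eqref{unbiased}.

Write $\one=\one_S$. For a matrix $M$ supported on the transpose of $S$, the products $M\one$, $\one M$ and $\one M\one$ are linear functions of its row sums, its column sums and its block sums respectively. Take $L=\exp(t\Psi)=\one+t\Psi+O(t^2)$, which is in $\T_S$ for a dense set of real $t$. Then $V_g\one=0$, and
\begin{equation}\label{orders}
\begin{aligned}
LV_gL&=t^2\,\Psi V_g\Psi+O(t^3),\\
LX_g^dL&=t\,(\Psi X_g^d\one+\one X_g^d\Psi)+O(t^2),\\
LP_gL&=\one P_g\one+O(t).
\end{aligned}
\end{equation}
The second line also holds for $Y_g^d$. The leading coefficients in the second and third lines do not depend on $g$.

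\emph{The ring.} Let $n\ge3$, and arrange signatures $g_1,\dots,g_n\in\{f,f'\}$ counterclockwise around a circle, with the legs $x_i,y_i$ of $g_i$ pointing outward. Then $u_i$ faces $v_{i+1}$, with indices modulo $n$. Join these by a constraint $L_i(u_i,v_{i+1})$, where $L_1=L_2=L$ and $L_3,\dots,L_n\in\T_S$ are arbitrary. Along the outside, add $K_0(y_i,x_{i+1})$ for $2\le i<n$, and $K_{s_i}(x_i,y_i)$ for $3\le i\le n$, with arbitrary algebraic $s_i\in(-1,1)$. Keep only the legs $x_1,y_1,x_2,y_2$. This is a planar gadget, and no copy has been reflected. If its four legs are in $A$, then so are all $x_i$ and $y_i$.

Put $R_i=\sum_{x,y\in A}g_iK_{s_i}$, again indexed by $v$ and $u$, and define
\[
Q=R_3L_3\cdots R_nL_n,\qquad T(M,M')=\tr(MLM'LQ).
\]
Abbreviate $\sum_dT(X^d_h,Y^d_g)$ by $T(X_h,Y_g)$, and similarly for the other pairs. The left side of \eqref{wick} does not change when $E_{12}$ and $E_{34}$ are shifted by the constant $e$. So with $h=g_1$ and $g=g_2$, identity \eqref{wick} for the ring says
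\begin{multline*}
T(P_h,P_g)\,T(V_h,V_g)-T(V_h,P_g)\,T(P_h,V_g)\\
=\frac1m\Big(T(X_h,Y_g)\,T(Y_h,X_g)-T(X_h,X_g)\,T(Y_h,Y_g)\Big).
\end{multline*}
By continuity this holds for all real $t$. We compare coefficients of $t^2$, using \eqref{orders}.

Each of the four factors on the right is $O(t)$, with a linear coefficient that does not depend on $g$. So the coefficient of $t^2$ on the right does not depend on $g$. On the left, $T(V_h,P_g)=O(t)$ because $V_h\one=0$, and $T(P_h,V_g)=O(t^2)$. So the coefficient of $t^2$ on the left is
\[
\tr(P_h\one P_g\one Q)\cdot\tr(V_h\Psi V_g\Psi Q).
\]
The first factor does not depend on $g$. It is positive, because there is a block on which $P_f$, $P_{f'}$ and all $R_i$ are nonzero, and the $L_i$ are positive on $S$. Hence the second factor does not depend on $g$. With $\Delta=V_f-V_{f'}$, we have proved
\begin{equation}\label{trace}
\tr(V_h\Psi\,\Delta\,\Psi\,R_3L_3\cdots R_nL_n)=0 .
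\end{equation}

This equation is linear in each of $V_h,R_3,L_3,\dots,R_n,L_n$, and these can be chosen independently. The matrix $\Delta$ is in the span of the choices for $V_h$. It is also in the span of the choices for $R_i$, since $R_i$ is a polynomial in $s_i$ that begins $P_{g_i}+s_i(V_{g_i}+eP_{g_i})$. The matrix $\Psi$ is in the span of $\T_S$. Therefore $\tr\big((\Delta\Psi)^n\big)=0$ for every $n\ge3$.

It follows that $\Delta\Psi$ is nilpotent, and so $\tr(\Delta\Psi)=0$. This says $\sum_{x\in A}(f-f')(E-e)\Psi=0$. Finally, $\sum_{x\in A}(f-f')\Psi=0$ by Lemma~\ref{sums}.
\end{proof}

We can now prove Theorem~\ref{determine}.

\begin{proof}[Proof of Theorem~\ref{determine}]
Call $H\in\T$ \emph{good} if $\Phi_f(H)=\Phi_{f'}(H)$ for all $f\sim f'$ of arity four.

If $H$ is good, then multiplying by $H(u,v)$ preserves $\sim$. Indeed, the new marginal on $u,v$ is the old one times $H$, and the new marginal on $x,y$ is $\Phi_f(H)$. The marginal on $x,u$ is obtained by applying $\Phi(H)$ to the signature with legs $x,u,u,v$, and the marginal on $v,x$ by applying it to the signature with legs $v,x,u,v$. These signatures arise by forgetting, duplicating and rotating. The same works with $y$ in place of $x$. By rotation, multiplying by $H(x,y)$ also preserves $\sim$.

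We prove that every $H$ is good by induction on its number $b$ of blocks. The case $b=0$ is trivial. Let $H\in\T_S$ have $b\ge1$ blocks, and let $f\sim f'$. Note that a matrix of product form has rank at least its number of blocks, with equality only if all blocks have rank one.

\medskip\noindent\emph{Step 1: $\one_S$ is good.}
Take any $H'\in\T$ and put $N(u,v)=\sum_{x,y}f\,H'(x,y)$. Define $N'$ likewise from $f'$. The matrices $N_1=\one_S^TN\one_S^T$ and $N_1'=\one_S^TN'\one_S^T$ arise in the same way from two signatures $f_1\sim f_1'$, obtained by attaching $\one_S$ to $u$ and $\one_S^T$ to $v$. By Lemma~\ref{sums}, applied after a rotation, $N_1$ and $N_1'$ have the same support, row sums and column sums. Both have rank at most $b$.

If they have $b$ blocks, then all blocks have rank one and $N_1=N_1'$. Otherwise both are good by induction. Taking the inner product of $\Phi_{f_1}(N_1)=\Phi_{f_1'}(N_1)$ with $H'$ gives $\langle N_1-N_1',N_1\rangle=0$. Similarly $\langle N_1-N_1',N_1'\rangle=0$, and again $N_1=N_1'$.

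In particular $N$ and $N'$ have the same sum on each block of $S$. Hence $\langle\Phi_f(\one_S)-\Phi_{f'}(\one_S),H'\rangle=0$. Taking $H'=\Phi_f(\one_S)$ and then $H'=\Phi_{f'}(\one_S)$ completes this step.

\medskip\noindent\emph{Step 2: A reduction.}
By Step 1 we may multiply $f$ and $f'$ by $\one_S(u,v)$, which does not change $\Phi_f(H)$ or $\Phi_{f'}(H)$. Now attach $H$ to $u$ and $H^T$ to $v$, obtaining $f_2\sim f_2'$. Then $\Phi_{f_2}(M)=\Phi_f(HMH)$ for every matrix $M$, and likewise for $f'$. The marginal of $f_2$ on its last two legs is supported on a union of blocks of $H^T$.

Choose a polynomial that vanishes at $0$ and equals $1$ at the nonzero eigenvalues of $HH^T$. It shows that $H=HMH$ for a linear combination $M$ of the matrices $H^T(HH^T)^j\in\T$. All of these have the same support as $H^T$.

After renaming, it therefore suffices to prove $\Phi_f(H)=\Phi_{f'}(H)$ in the following situation. The common marginal $P$ of $f$ and $f'$ on $u,v$ has a support $S$ with at most $b$ blocks, and $H\in\T$ is positive on $S$. Let $S_0$ be the support of the common marginal on $x,y$.

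\medskip\noindent\emph{Step 3: For all $\Theta\in U_{S_0}$ and $\Psi\in U_S$,}
\begin{equation}\label{mixed}
\sum(f-f')\,\Theta(x,y)\,\Psi(u,v)=0 .
\end{equation}
Decompose $\Theta$ on each block $A\times B$ of $S_0$ by Lemma~\ref{normal}(a). The terms that are functions of $x$ alone or of $y$ alone contribute zero, by Lemma~\ref{sums}. Consider a term $E_C$, and convert the leg $y$ in both signatures. By Lemma~\ref{attach} and \eqref{convert}, we may now assume that $x\in A$ if and only if $y\in A$, and we must show
\begin{equation}\label{goal}
\sum_{x\in A}(f-f')\,E(x,y)\,\Psi(u,v)=0 .
\end{equation}
If \eqref{unbiased} holds, this is Lemma~\ref{ring}.

Suppose that \eqref{unbiased} fails for a coordinate $\eps_d(x)$. The case of $\eps_d(y)$ is the same. Let $G$ be the marginal of $f$ on $x,u$, and put
\[
N=(K_{1/2}\,G\,\one_S)(K_{1/2}\,G\,\one_S)^T\in\T .
\]
On $A\times A$ this matrix is positive and depends only on $\eps$. By Lemma~\ref{chart}, applied to $N\circ K_0$, it is a positive multiple of some $K_\tau$ there. The failure of \eqref{unbiased} gives $\sum_{x,x'\in A}\eps_d(x)N(x,x')\eps_d(x')>0$, so $\tau\ne0$. Thus $N$ has a block of rank at least two, while its total rank is at most $b$. So $N$ has fewer than $b$ blocks.

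By induction every entrywise power $N^{\circ j}$ is good, so multiplying by $N(x,y)^j$ preserves $\sim$. Lemma~\ref{sums} now gives
\[
\sum_{x\in A}(f-f')\,N(x,y)^j\,\Psi(u,v)=0\qquad\text{for all }j\ge0 .
\]
On $A\times A$ we have $K_\tau=(1+\tau)^{(m+E)/2}(1-\tau)^{(m-E)/2}$, which is a strictly monotone function of $E$. Hence $E$ is a polynomial in the entries of $N$ there, and \eqref{goal} follows.

\medskip\noindent\emph{Step 4: Conclusion.}
Fix a rational $\Theta\in U_{S_0}$. For a dense set of real $t$, the matrix $\sum_{x,y}f\exp(t\Theta(x,y))$, indexed by $u,v$, is in $\T_S$. So its logarithm lies in $U_S$ for all $t$. Differentiating at $t=0$ gives
\[
\sum_{x,y}f\,\Theta=P\circ\Psi_f\qquad\text{for some }\Psi_f\in U_S .
\]
The same holds for $f'$, with the same $P$. Apply \eqref{mixed} to $\Psi=\Psi_f-\Psi_{f'}$. We get $\sum_{u,v}P(u,v)\Psi(u,v)^2=0$, so $\Psi_f=\Psi_{f'}$.

Taking inner products with $H$ yields $\langle\Phi_f(H)-\Phi_{f'}(H),\Theta\rangle=0$. By linearity this holds for all $\Theta\in U_{S_0}$. Since $H$ is positive on $S$, both $\Phi_f(H)$ and $\Phi_{f'}(H)$ are in $\T_{S_0}$. They are equal by Lemma~\ref{birch}.
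\end{proof}

\section{Counting is equivalent to deciding}\label{sec:algorithm}

Call two subsets of $D^4$ \emph{equivalent} if their indicator functions give the same support in every binary environment. There are finitely many subsets. So there are finitely many binary environments $\Xi_1,\dots,\Xi_p$ that distinguish all inequivalent pairs. Define
\[
\mathcal L_\F=\big\{(\Gamma,j,a,a'):\ \Gamma\text{ is a gadget of arity four over }\F,\ \ \Xi_j[\Gamma](a,a')>0\big\}.
\]
An assignment of positive weight certifies membership, so $\mathcal L_\F\in{\rm NP}$. By Lemma~\ref{simulate}(b), $\mathcal L_\F$ reduces to $\PlCSP(\F)$. It also reduces to $\operatorname{Pl\text{-}CSP}_4(\F)$, since $q^4$ queries give the support of $\Gamma$.

\begin{lemma}\label{join}
Let $\Gamma$ be a gadget of arity four over $\F$, with signature $f$. Given $\Gamma$ and the pair marginals of $f$, the matrix $\Phi_f(I)$ can be computed in polynomial time with an oracle for $\mathcal L_\F$.
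\end{lemma}
\begin{proof}
A constant number of queries determines the equivalence class of the support of $f$. Consider the following conditions on unknowns $f'\in\K^{D^4}$ and $G\in\K^{D^2}$:
\begin{itemize}
\item $f'$ lies in $\mathscr V_4$ and is nonnegative;
\item the support of $f'$ is in that equivalence class;
\item $f'$ has the given pair marginals;
\item $G=\Phi_{f'}(I)$.
\end{itemize}
The variety $\mathscr V_4$ is defined by a fixed finite set of polynomials with algebraic coefficients. So these conditions form a fixed semialgebraic system, in which the marginals are parameters. One solution has $f'=f$. Every solution has $f'\sim f$, so by Theorem~\ref{determine} every solution has $G=\Phi_f(I)$.

The number of variables, the number of polynomials and their degrees are constants. Quantifier elimination over real closed fields therefore finds $G$ in time polynomial in the size of the parameters \cite{BPR06}. Its entries lie in the number field generated by the values of $\F$, and factoring over that field \cite{Len83} returns them in a fixed basis.
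\end{proof}

\begin{theorem}\label{easy}
If Conditions I and II hold, then $\PlCSP(\F)$ is polynomial-time Turing equivalent to $\mathcal L_\F$.
\end{theorem}
\begin{proof}
It remains to compute $Z(\Omega)$ with an oracle for $\mathcal L_\F$. We may assume that $\Omega$ is connected. Choose a spanning tree of its incidence graph. For each edge outside the tree, from a constraint to a variable $z$, replace its endpoint $z$ by a new variable $z'$, and give $z$ and $z'$ one leg each.

The result is a gadget whose graph is a tree. If it has no legs, dynamic programming on the tree gives $Z(\Omega)$. Otherwise dynamic programming gives all its pair marginals. Its legs are matched in pairs by the edges that were cut. This matching is non-crossing, because those edges are disjoint arcs in the single face of the tree.

A non-crossing matching always has a pair of consecutive legs $u,v$. Join them, that is, identify their variables and forget both legs. For any two other legs $x,y$, the new marginal on $x,y$ is $\Phi_f(I)$, where $f$ is the old marginal on $x,y,u,v$. We know a gadget for $f$ and all pair marginals of $f$. So Lemma~\ref{join} computes the new marginal.

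Repeat this until two legs remain. The trace of their marginal is $Z(\Omega)$. Lemma~\ref{join} is used $O(|\Omega|^3)$ times. Every number passed from one round to the next is an entry of the signature of a gadget of size $O(|\Omega|)$ over $\F$, so it has polynomial size.
\end{proof}

Theorem~\ref{main} follows from Theorems~\ref{hard} and~\ref{easy}. For Corollary~\ref{taylor}, note that an idempotent polymorphism preserves all pinning constraints. So under its hypothesis $\operatorname{Pl\text{-}CSP}_4(\F)$ is in P, by \cite{Bul17,Zhu20}.

\end{document}
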